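\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Mob}{\operatorname{Mob}}

\begin{document}
\title{Beta integrals, Wilson polynomials and rings of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{$q$-beta integral, constant term identity, multivariable Wilson polynomials, exceptional root systems, Hilbert series, roots of unity}

\begin{abstract}
A representation of a semisimple group defines a weight function of Askey--Wilson type. Under an explicit inequality on the weights of the representation, we prove that the total mass is a finite product of $q$-shifted factorials, which can be read off from the Hilbert series of the ring of invariants. The proof is uniform, and its borderline case is a short new proof of Macdonald's constant term conjecture. We obtain the beta integrals of types $E_6$ and $E_7$ predicted by gauge theory, together with their bilateral sums and their limits for $q\rightarrow1$. We also show that the Wilson polynomials have analogues of types $G_2$, $F_4$, $E_6$ and $E_7$, which are eigenfunctions of a second order difference operator with explicit spectrum.
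\end{abstract}

\maketitle

\section{Introduction}
Each family of orthogonal polynomials in Macdonald's theory comes with a product formula for the total mass of its weight. For reduced root systems this is the constant term conjecture \cite{M2}. Cherednik \cite{Ch} proved it with double affine Hecke algebras, and other uniform proofs were given in \cite{Ca} and \cite{FGT}. For the Koornwinder polynomials \cite{K} the formula is Gustafson's extension \cite{Gu1} of the Askey--Wilson integral \cite{AW}. The limit $q\rightarrow1$ leads to Van Diejen's multivariable Wilson polynomials \cite{D}, which Groenevelt \cite{G} derived from a rational double affine Hecke algebra. He computes their norms relative to the total mass, which he takes from \cite{Gu1}, and he suggests that they should stand at the top of the hypergeometric families attached to root systems.

These polynomials belong to type $C_n$. There are, however, beta integrals with several parameters that lie outside Macdonald's theory. They were found for types $A_n$, $C_n$ and $G_2$ by Gustafson \cite{Gu2} and by Gustafson and Rakha \cite{GR}, and for $F_4$ by Ito \cite{I}, by arguments adapted to each case. Integrals and sums of types $E_6$ and $E_7$ were conjectured by Okazaki and Smith \cite{OS}. In gauge theory such identities express confinement, and the factors of the product are expected to correspond to generators and relations of a ring of invariants, see \cite{DGP}, \cite{GN}, \cite{OS}. This leaves two questions. Is there a single theorem behind these integrals, and do the exceptional root systems have Wilson polynomials?

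In this paper we answer both. Let $N=N_1\oplus\cdots\oplus N_p$ be a representation of a simply connected semisimple group $G$ of rank $r$, with roots $\alpha$ and Weyl group $W$. Put $a_\mu=a_j$ for the weights $\mu$ of $N_j$, and consider the constant term
\begin{equation}\label{eq:Z}
Z(a;q)=\frac{(q;q)_\infty^r}{|W|}\CT(\Delta),\qquad
\Delta=\frac{\prod_\alpha(e^\alpha;q)_\infty}{\prod_\mu(a_\mu e^\mu;q)_\infty}.
\end{equation}
The adjoint representation gives Macdonald's weight. Four copies of $\mathbb C^{2n}$ and the second fundamental representation of $\mathrm{Sp}_{2n}$ give Koornwinder's weight. For $q=0$ we obtain the Hilbert series $H(a)=\prod_m(1-a^m)^{-c_m}$ of the ring $S(N)^G$. Our main result is that
\begin{equation}\label{eq:main}
Z(a;q)=\prod_m(a^m;q)_\infty^{-c_m},\qquad\text{with only finitely many }c_m\neq0,
\end{equation}
whenever
\[
\sum_{\mu(\xi)>0}\binom{\mu(\xi)}{2}<\sum_{\alpha(\xi)>0}\binom{\alpha(\xi)}{2}
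\]
for all nonzero $\xi$ in the coroot lattice (Theorem \ref{thm:main}). If equality is allowed, a second group of factors appears, and Macdonald's conjecture follows from the theorems of Chevalley and Bott on the degrees of $W$.

For a class of representations of simple groups we also construct a second order difference operator that is symmetric with respect to $\Delta$. It gives \eqref{eq:main} in further cases (Theorem \ref{thm:strict}), and it has the corresponding orthogonal polynomials as eigenfunctions. For $q\rightarrow1$ it generalizes the operator of \cite[Section 6.3]{G}. This produces Wilson polynomials of types $G_2$, $F_4$, $E_6$, $E_7$ with $4$, $3$, $4$, $3$ parameters. For example, let $\mu$ run over the $56$ minuscule weights of $E_7$, let $m$ run over $\mathbb Z_{\geq0}^3$, and put $A=a_1+a_2+a_3$. Then the total mass of the Wilson weight of type $E_7$ is
\begin{multline*}
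\frac1{|W|}\int_{\mathbb R^7}\frac{\prod_{j=1}^3\prod_\mu\Gamma(a_j+\mathrm i\mu(y))}{\prod_\alpha\Gamma(\mathrm i\alpha(y))}\frac{dy}{(2\pi)^7}
=\frac{\Gamma(4A)\Gamma(6A)}{\Gamma(12A)}\prod_{i<j}\Gamma(a_i+a_j)\\
\times\prod_{|m|=4}\Gamma(m\cdot a)\prod_{|m|=3}\Gamma(3A-m\cdot a)\prod_{|m|=2}\Gamma(2A+m\cdot a).
\end{multline*}

The idea of the proof is to treat $q$ as a variable on the Riemann sphere. The coefficients of the plethystic logarithm of $Z$ are rational in $q$. We show that their poles at roots of unity cancel, except for a simple pole at $q=1$. The inequality says that they vanish at $q=\infty$, so they are determined by their values at $q=0$. Series with such a cancellation were called admissible by Kontsevich and Soibelman \cite{KS}. For Nahm sums, admissibility is studied through $q$-difference equations and roots of unity in \cite{GSWZ}. Determining a plethystic logarithm by its limits is the rigidity method of \cite{O}. What makes these ideas work here is that an affine Lie algebra has only one integrable highest weight module of level zero.

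Section \ref{sec:weight} fixes notation. In Section \ref{sec:roots} we prove the cancellation, for an arbitrary representation, and in Section \ref{sec:eval} we deduce the product formula and Macdonald's conjecture. The difference operator and its eigenfunctions are the subject of Section \ref{sec:operator}. Section \ref{sec:limits} contains the bilateral sums and the limit $q\rightarrow1$, and Section \ref{sec:exc} treats the exceptional root systems.

\section{The weight function}\label{sec:weight}
This section collects the facts on root systems and power series that we need. We write $(z;q)_k=\prod_{i=0}^{k-1}(1-zq^i)$ and $t_+=\max(t,0)$. For $m\in\mathbb Z_{\geq0}^p$ we put $a^m=\prod_ja_j^{m_j}$ and $|m|=\sum_jm_j$.

\subsection{The affine denominator}
Let $G$ be a simply connected complex semisimple group with maximal torus $\mathbb T$, root system $R$, weight lattice $P$ and coroot lattice $Q^\vee$. Put $\mathfrak t=Q^\vee\otimes\mathbb R$. Let $\rho$ be half the sum of the positive roots, let $\varepsilon$ be the sign character of $W$, and let $\delta=\sum_w\varepsilon(w)e^{w\rho}$. For $\nu\in\mathfrak t$ we define
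\[
\nu^*=\sum_{\alpha\in R^+}\alpha(\nu)\alpha,\qquad \|\nu\|^2=\nu^*(\nu).
\]
If $\nu\in Q^\vee$, then $\|\nu\|^2\equiv2\rho(\nu)\equiv0$ modulo $2$. Hence $(\alpha^\vee)^*=h_\alpha\alpha$ with $h_\alpha\in\mathbb Z$. If $G$ is simple with highest root $\theta$, then $h=h_\theta=\rho(\theta^\vee)+1$ is the dual Coxeter number.

For $\nu\in Q^\vee$ let $T_\nu e^\lambda=q^{\lambda(\nu)}e^\lambda$. Macdonald's denominator identity \cite{M1} states that
\begin{equation}\label{eq:Xi}
\Xi:=\delta\,(q;q)_\infty^r\prod_{\alpha\in R}(qe^\alpha;q)_\infty
=\sum_{\nu\in Q^\vee}\sum_{w\in W}\varepsilon(w)\,q^{\rho(\nu)+\|\nu\|^2/2}\,e^{w(\rho+\nu^*)}.
\end{equation}
In particular $T_\nu\Xi=q^{-\|\nu\|^2/2}e^{-\nu^*}\Xi$.

\begin{lem}\label{lem:alcove}
\begin{enumerate}[(i)]
\item Let $\xi\in\mathfrak t$ with $\xi^*\in P$. Then either $\xi^*\in W\rho+(Q^\vee)^*$, or $\alpha(\xi)\in\mathbb Z$ for some root $\alpha$.
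\item Let $F$ be a function from $P$ to a $\mathbb Q[q^{\pm1}]$-module such that
\begin{equation}\label{eq:F}
F(w\lambda)=\varepsilon(w)F(\lambda),\qquad F(\lambda)=q^{\lambda(\nu)-\|\nu\|^2/2}F(\lambda-\nu^*),
\end{equation}
for $w\in W$ and $\nu\in Q^\vee$. If $F(\rho)=0$, then $F=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that $G$ is simple. The map $\xi\mapsto\xi^*$ carries the open fundamental alcove of $W\ltimes Q^\vee$ onto the set of strictly dominant $\lambda$ with $\lambda(\theta^\vee)<h$. The only element of $P$ in this set is $\rho$.

(ii) Clearly $F$ vanishes on $W\rho+(Q^\vee)^*$. For any other $\lambda=\xi^*$, choose $\alpha$ as in (i) and put $\nu=\alpha(\xi)\alpha^\vee$. Then $s_\alpha\lambda=\lambda-\nu^*$, and evaluating this at $\nu$ gives $\lambda(\nu)=\|\nu\|^2/2$. So $F(\lambda)=-F(\lambda)$.
\end{proof}

\subsection{The total mass}
We fix a finite-dimensional representation $N=N_1\oplus\cdots\oplus N_p$ of $G$. Sums and products over $\mu$ run over the weights of $N$ with multiplicities, zero weights included. Those over $\alpha$ run over $R$. The constant term $\CT$ is the normalized integral over the compact torus in $\mathbb T$.

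The function $Z$ in \eqref{eq:Z} is holomorphic on the polydisc $|q|,|a_j|<1$, and its Taylor coefficients are integers. By Weyl's integration formula
\[
Z(a;0)=H(a):=\sum_m\dim\big(S^{m_1}N_1\otimes\cdots\otimes S^{m_p}N_p\big)^G\,a^m.
\]
We define integers $c_m$, $m\neq0$, by $H(a)=\prod_m(1-a^m)^{-c_m}$.

Put $\Omega=\Xi/\prod_\mu(a_\mu e^\mu;q)_\infty$. Since $\Omega$ is anti-invariant, $Z=\CT(e^{-\rho}\Omega)$. Euler's expansion of $1/(z;q)_\infty$ and \eqref{eq:Xi} now give
\begin{equation}\label{eq:expansion}
Z=\sum_{\nu,w,k}\varepsilon(w)\,q^{\rho(\nu)+\|\nu\|^2/2}\prod_\mu\frac{a_\mu^{k_\mu}}{(q;q)_{k_\mu}},
\end{equation}
where the sum is over $\nu\in Q^\vee$, $w\in W$ and integers $k_\mu\geq0$ with
\begin{equation}\label{eq:constraint}
\sum_\mu k_\mu\mu=w\rho-\rho-\nu^*.
\end{equation}
So $Z\in\mathbb Q(q)[[a]]$ and $Z(0;q)=1$. There are unique integers $c_{m,k}$ such that
\begin{equation}\label{eq:cmk}
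Z=\prod_{m\neq0}\prod_{k\geq0}(q^ka^m;q)_\infty^{-c_{m,k}}
\end{equation}
as formal power series. We put $C_m(q)=\sum_kc_{m,k}q^k$, so that $C_m(0)=c_m$. Writing $a^d=(a_1^d,\ldots,a_p^d)$ for an integer $d$, we have
\begin{equation}\label{eq:log}
\log Z=\sum_{d\geq1}\frac1d\,\Phi(a^d;q^d),\qquad \Phi(a;q)=\sum_m\frac{C_m(q)}{1-q}\,a^m.
\end{equation}

We will use two further known results. The first is Knop's inequality \cite{Kn}, valid for every representation of a connected semisimple group: the degree of the rational function $H(t,\ldots,t)$ satisfies
\begin{equation}\label{eq:Knop}
-\deg H(t,\ldots,t)\leq\dim N.
\end{equation}
The second is a form of Kronecker's theorem.
\begin{lem}\label{lem:Kronecker}
Suppose that $b\in\mathbb Z[z_1,\ldots,z_k]$ has constant term $\pm1$ and no zeros in the open unit polydisc. Then $\pm b$ is a finite product of factors $(1-z^m)^{\pm1}$ with $m\in\mathbb Z_{\geq0}^k$.
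\end{lem}
\begin{proof}
The mean of $\log|b|$ over the torus $|z_i|=t$ is zero for $t<1$, and by continuity als for $t=1$. By \cite{By} such a polynomial is, up to a sign and a monomial, a product of cyclotomic polynomials in monomials $z^v$, $v\in\mathbb Z^k$. If some $v$ had entries of both signs, then $b$ would have zeros in the polydisc.
\end{proof}

\section{Roots of unity}\label{sec:roots}
Throughout this section $N$ is arbitrary. We show that the series $C_m(q)$ are polynomials.

\subsection{The moment functional}
For $g\in\mathbb Z[P]$ and $f\in\mathbb Z[P]^W$ we define
\[
\Lambda(g)=\frac{\CT(g\Omega)}{Z},\qquad \langle f\rangle=\frac{\CT(f\Delta)}{\CT(\Delta)}=\Lambda(e^{-\rho}f),
\]
and we extend these maps linearly in $q$ and $a$. The functional $\Lambda$ is anti-invariant, and $\Lambda(e^{-\rho})=1$. Put
\[
B_\nu=\prod_\mu(a_\mu e^\mu;q)_{\mu(\nu)_+}.
\]
Then $T_\nu(B_{-\nu}\Omega)=q^{-\|\nu\|^2/2}e^{-\nu^*}B_\nu\Omega$. As $T_\nu$ preserves constant terms,
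\begin{equation}\label{eq:recursion}
\Lambda(gB_{-\nu})=q^{-\|\nu\|^2/2}\,\Lambda\big(e^{-\nu^*}B_\nu\,T_\nu g\big),\qquad\nu\in Q^\vee.
\end{equation}

\begin{lem}\label{lem:Laurent}
The values $\Lambda(e^\lambda)$ lie in $\mathbb Q[q^{\pm1}][[a]]$.
\end{lem}
\begin{proof}
Let $F_m(\lambda)$ be the class in $\mathbb Q(q)/\mathbb Q[q^{\pm1}]$ of the coefficient of $a^m$ in $\Lambda(e^\lambda)$. Assume that $F_{m'}=0$ whenever $|m'|<|m|$. Since $B_{\pm\nu}=1$ at $a=0$, relation \eqref{eq:recursion} shows that $F_m$ satisfies \eqref{eq:F}. Moreover $F_m(\rho)=\pm F_m(-\rho)=0$. Hence $F_m=0$ by Lemma \ref{lem:alcove}.
\end{proof}

So $\Lambda$ can be specialized at any $q\neq0$, although $Z$ has poles at roots of unity. Let $\psi_n$ be the ring endomorphism of $\mathbb Z[P]$ with $\psi_ne^\lambda=e^{n\lambda}$.

\begin{prop}\label{prop:Frobenius}
Let $\zeta$ be a primitive $n$th root of unity and $f\in\mathbb Z[P]^W$. Then
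\[
\langle\psi_nf\rangle(a;\zeta)=\langle f\rangle(a^n;1).
\]
\end{prop}
\begin{proof}
Set $q=\zeta$. We work over the local ring $\mathcal O=\mathbb C[a]/(a_1,\ldots,a_p)^M$, with $M$ arbitrary. We have $T_{n\nu}=1$ and $B_{n\nu}=\prod_\mu(1-a_\mu^ne^{n\mu})^{\mu(\nu)_+}$, and every $B_\nu$ is a unit of $\mathcal O[P]$. By \eqref{eq:recursion} for $n\nu$, the functional $\Lambda$ therefore factors through the quotient of $\mathcal O[P]$ by the relations
\begin{equation}\label{eq:Bethe}
e^{n\nu^*}=\prod_\mu(1-a_\mu^ne^{n\mu})^{\mu(\nu)},\qquad\nu\in Q^\vee.
\end{equation}
Both sides are multiplicative in $\nu$, so these are $r$ equations on $\mathbb T$. At $a=0$ they have invertible Jacobian and define a finite subgroup. By Hensel's lemma each point of this subgroup lifts to a unique solution $x\in\mathbb T(\mathcal O)$, and the quotient ring is the ring of $\mathcal O$-valued functions on the set $X$ of solutions. Thus
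\[
\Lambda(g)=\sum_{x\in X}\omega(x)g(x)
\]
for unique elements $\omega(x)\in\mathcal O$.

The set $X$ is stable under $W$ and under multiplication by $\zeta^\nu\in\mathbb T$, $\nu\in Q^\vee$. Anti-invariance and \eqref{eq:recursion} give
\[
\omega(wx)=\varepsilon(w)\omega(x),\qquad \omega(\zeta^\nu x)=u_\nu(x)\omega(x),
\]
where $u_\nu\in\mathcal O[P]$ reduces to $\zeta^{-\|\nu\|^2/2}e^{-\nu^*}$ at $a=0$.

Let $\bar x$ be the value of $x$ at $a=0$, and write $\bar x^n=\exp(2\pi\mathrm i\xi)$. Then $\xi^*\in P$ by \eqref{eq:Bethe}. Suppose that $\alpha(\xi)\in\mathbb Z$ for a root $\alpha$. Then $e^\alpha(\bar x)=\zeta^{-k}$ for some integer $k$, so that $s_\alpha\bar x=\zeta^\nu\bar x$ with $\nu=k\alpha^\vee$. By the uniqueness of lifts $s_\alpha x=\zeta^\nu x$, and hence $(1+u_\nu(x))\omega(x)=0$. At $a=0$ the element $u_\nu(x)$ reduces to $\zeta^{-k^2h_\alpha}\zeta^{k^2h_\alpha}=1$. It follows that $\omega(x)=0$.

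By Lemma \ref{lem:alcove}(i), for all remaining $x$ the point $\bar x^n$ is $W$-conjugate to $\exp(2\pi\mathrm i\xi_0)$, where $\xi_0^*=\rho$. Let $y(a)\in\mathbb T(\mathbb C[[a]])$ be the solution of \eqref{eq:Bethe} for $n=1$ that lifts this point. Again by uniqueness, $x^n$ is $W$-conjugate to $y(a^n)$. Therefore
\[
\langle\psi_nf\rangle=\sum_x\omega(x)e^{-\rho}(x)f(x^n)=f(y(a^n))\,\Lambda(e^{-\rho})=f(y(a^n)).
\]
Comparison with the case $n=1$ completes the proof.
\end{proof}

\subsection{Cancellation of poles}
\begin{thm}\label{thm:admissible}
For every representation $N$ and every $m$ we have $C_m(q)\in\mathbb Z[q]$.
\end{thm}
\begin{proof}
Let $D=\sum_ja_j\,\partial/\partial a_j$. Differentiating $\Delta$ gives
\[
D\log Z=\sum_{k\geq1}\frac{x_k(a;q)}{1-q^k},\qquad x_k(a;q)=\Big\langle\sum_\mu a_\mu^ke^{k\mu}\Big\rangle.
\]
By \eqref{eq:log} we also have $D\log Z=\sum_d(D\Phi)(a^d;q^d)$. Inverting this with the M\"obius function $\Mob$, we find
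\[
D\Phi=\sum_{k\geq1}\frac1{1-q^k}\sum_{d\mid k}\Mob(d)\,x_{k/d}(a^d;q^d).
\]
Only the terms with $k\leq|m|$ contribute to the coefficient of $a^m$. By Lemma \ref{lem:Laurent} the inner sums have coefficients in $\mathbb Q[q^{\pm1}]$.

Let $\zeta$ be a root of unity whose order $n>1$ divides $k$. For $d\mid k$ put $l=\operatorname{lcm}(n,d)$. Then $\zeta^d$ has order $l/d$, which divides $k/d$. Proposition \ref{prop:Frobenius} gives
\[
x_{k/d}(a^d;\zeta^d)=x_{k/l}(a^l;1),
\]
which depends on $d$ only through $l$. Choose a prime divisor $n_0$ of $n$, and pair each squarefree $d$ prime to $n_0$ with $n_0d$. This preserves $l$ and changes the sign of $\Mob(d)$. So the inner sum vanishes at $q=\zeta$.

It follows that $(1-q)D\Phi$ has coefficients in $\mathbb Q[q^{\pm1}]$. Its coefficients are the series $|m|C_m(q)\in\mathbb Z[[q]]$, which proves the theorem.
\end{proof}

\section{Evaluation of the integral}\label{sec:eval}
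We now bound the degrees of the polynomials $C_m$ by letting $q$ tend to infinity.

\subsection{The product formula}
For $\xi\in Q^\vee$ we define
\[
\sigma(\xi)=\sum_\alpha\binom{\alpha(\xi)_+}{2}-\sum_\mu\binom{\mu(\xi)_+}{2}.
\]

\begin{lem}\label{lem:degree}
As a rational function of $q$, the term of \eqref{eq:expansion} labeled by $(\nu,w,k)$ has degree at most $-\sigma(-\nu)$. If $\nu=0$ and $k\neq0$, its degree is negative.
\end{lem}
\begin{proof}
The degree is $\rho(\nu)+\frac12\|\nu\|^2-\sum_\mu\binom{k_\mu+1}2$, which gives the second statement. For integers $k\geq0$ and $l$ we have
\begin{equation}\label{eq:binom}
\binom{k+1}2\geq kl-\binom{l_+}2.
\end{equation}
This is clear for $l<0$, and for $l\geq0$ the difference is $\frac12(k-l)(k-l+1)$. Put $\xi=-\nu$. By \eqref{eq:constraint},
\[
\sum_\mu k_\mu\mu(\xi)=(w\rho)(\xi)+\rho(\nu)+\|\nu\|^2.
\]
Using \eqref{eq:binom} with $l=\mu(\xi)$, we see that the degree is at most
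\[
-\tfrac12\|\xi\|^2-(w\rho)(\xi)+\sum_\mu\binom{\mu(\xi)_+}2.
\]
Since $-(w\rho)(\xi)\leq\frac12\sum_{\alpha\in R^+}|\alpha(\xi)|$, this is at most $-\sigma(\xi)$.
\end{proof}

\begin{thm}\label{thm:main}
\begin{enumerate}[(i)]
\item Suppose that $\sigma\geq0$ on $Q^\vee$. Then $Z(a;q)$ has a coefficientwise limit for $q\rightarrow\infty$. If this limit is written as $\prod_m(1-a^m)^{-c'_m}$, then
\[
Z(a;q)=\prod_m\frac{(qa^m;q)_\infty^{c'_m}}{(a^m;q)_\infty^{c_m}}
\]
as formal power series.
\item Suppose that $\sigma(\xi)>0$ for all nonzero $\xi\in Q^\vee$. Then only finitely many $c_m$ are nonzero, and \eqref{eq:main} holds for $|q|,|a_j|<1$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) By Lemma \ref{lem:degree} the coefficients of $Z$ are regular at $q=\infty$. By \eqref{eq:log} and induction on $|m|$, the function $C_m(q)/(1-q)$ is then regular at $\infty$, with value $c'_m$. As $C_m$ is a polynomial, $C_m(q)=c_m-c'_mq$.

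(ii) Now the limit of $Z$ is $1$, so $c'_m=0$. It remains to prove finiteness. Put $F(a)=\sum_mc_ma^m$. Differentiating \eqref{eq:log} at $q=0$ gives $F=(\partial_qZ)(a;0)/H(a)$. Hence $F$ is meromorphic on the unit polydisc, and holomorphic where $H\neq0$.

Suppose that $H$ has zeros in this polydisc. Let $\varrho\in(0,1)$ be the infimum of $\max_j|a_j|$ over these zeros, and choose a zero $a$ with $\max_j|a_j|<\sqrt\varrho$. In
\[
\log H(ta)=F(ta)+\sum_{d\geq2}\frac1dF(t^da^d),
\]
which holds for small $t$, the last sum is holomorphic on a neighborhood of $|t|\leq1$. So the logarithmic derivative of $H(ta)$ is the derivative of a meromorphic function, and has no residue at $t=1$. This contradicts $H(a)=0$.

By the Hilbert--Serre theorem $H$ is an integer polynomial divided by finitely many factors $1-a^m$. Lemma \ref{lem:Kronecker} applies to the numerator.
\end{proof}

The following two conditions will occur repeatedly:
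\begin{align}
\sum_\mu\mu(\xi)^2&=\sum_\alpha\alpha(\xi)^2,&&\xi\in\mathfrak t,\label{eq:index}\\
\sum_\mu|\mu(\xi)|&>\sum_\alpha|\alpha(\xi)|,&&\xi\in\mathfrak t\setminus\{0\}.\label{eq:decay}
\end{align}
The first says that $N$ and the adjoint representation have the same Dynkin index. If $N$ is self-dual and satisfies \eqref{eq:index}, then $4\sigma$ is the difference of the two sides of \eqref{eq:decay}.

\begin{cor}\label{cor:selfdual}
Formula \eqref{eq:main} holds for every self-dual representation satisfying \eqref{eq:index} and \eqref{eq:decay}.
\end{cor}

\begin{rem}
For Koornwinder's weight $\sigma(\xi)=\sum_i|\xi_i|$. In rank one $N$ consists of four copies of $\mathbb C^2$. The six determinants and the Pl\"ucker relation then give the Askey--Wilson integral
\[
Z=\frac{(a_1a_2a_3a_4;q)_\infty}{\prod_{i<j}(a_ia_j;q)_\infty}.
\]
For five copies $\sigma$ takes negative values and \eqref{eq:main} fails, since $H(t,\ldots,t)=(1+3t^2+t^4)/(1-t^2)^7$ has zeros in the unit disc.
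\end{rem}

\subsection{The adjoint representation}
Let $G$ be simple, and let $d_1,\ldots,d_r$ be the degrees of $W$. We recover the constant term identity of \cite{M2}, \cite{Ch} for equal parameters.

\begin{cor}\label{cor:Macdonald}
For $|q|,|t|<1$,
\[
\frac1{|W|}\CT\prod_\alpha\frac{(e^\alpha;q)_\infty}{(te^\alpha;q)_\infty}
=\prod_{i=1}^r\frac{(t;q)_\infty(qt^{d_i-1};q)_\infty}{(q;q)_\infty(t^{d_i};q)_\infty}.
\]
\end{cor}
\begin{proof}
Let $N$ be the adjoint representation and $a=t$. Then $\sigma=0$, and $H=\prod_i(1-t^{d_i})^{-1}$ by Chevalley's theorem. To find the limit for $q\rightarrow\infty$ we list the terms of degree zero in Lemma \ref{lem:degree}.

Fix $\xi=-\nu$ and put $R_\xi=\{\alpha\mid\alpha(\xi)>0\}$. Equality in the two estimates of the proof means that $R_\xi\subset wR^-$, that $k$ is supported on $R_\xi$, and that $k_\alpha\in\{\alpha(\xi)-1,\alpha(\xi)\}$ there. Let $S\subset R_\xi$ be the set where $k_\alpha=\alpha(\xi)-1$. Then \eqref{eq:constraint} reads $w\rho+\sum_{\alpha\in S}\alpha=\rho$. The left hand side has the form $\frac12\sum_{\alpha\in R^+}\pm\alpha$, so the condition is $S=R^+\cap wR^-$. It follows that $S=R^+\cap R_\xi$, and that $wR^-$ is the union of $R_\xi$ and the negative roots vanishing on $\xi$.

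Thus each $\xi$ gives exactly one term. Its degree in $t$ is
\[
l(\xi)=\sum_{\alpha\in R^+}|\alpha(\xi)|-|R^+\cap R_\xi|.
\]
Its limit is $\varepsilon(w)(-t)^{l(\xi)}=t^{l(\xi)}$, since $w$ has length $|S|$ and $\sum_{\alpha\in R^+}|\alpha(\xi)|$ is even. The number $l(\xi)$ counts the affine walls strictly separating $\xi$ from the open fundamental alcove, so it is the minimal length in the coset of $\xi$ in $(W\ltimes Q^\vee)/W$. By Bott's formula \cite{Bo}, $\sum_\xi t^{l(\xi)}=\prod_i(1-t^{d_i-1})^{-1}$. Now apply Theorem \ref{thm:main}(i), and remove the $r$ zero weights from \eqref{eq:Z}.
\end{proof}

\section{The difference operator}\label{sec:operator}
In this section $G$ is simple. We single out the representations for which there is an analogue of the Askey--Wilson operator. They need not be self-dual.

\subsection{Representations of Wilson type}
For a long root $\beta$ orthogonal to $\theta$ we put
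\[
d_\beta=\#\{\alpha\mid\alpha(\theta^\vee)=\alpha(\beta^\vee)=1\}-\#\{\mu\mid\mu(\theta^\vee)=\mu(\beta^\vee)=1\}.
\]
\begin{Def}\label{def:Wilson}
The representation $N$ is of Wilson type if
\begin{enumerate}[(i)]
\item $|\mu(\beta^\vee)|\leq1$ for all weights $\mu$ and long roots $\beta$,
\item \eqref{eq:index} holds, and $\sum_\mu\mu(\xi)^3=0$ for all $\xi\in\mathfrak t$,
\item $d_\beta\geq0$ for all long roots $\beta$ orthogonal to $\theta$.
\end{enumerate}
It is strict if moreover all $d_\beta$ are positive.
\end{Def}
The cubic condition is automatic outside type $A$. Polarizing the two identities in (ii) at $\theta^\vee$ gives
\begin{equation}\label{eq:half}
\sum_\mu\mu(\theta^\vee)_+\,\mu=h\theta=\sum_\alpha\alpha(\theta^\vee)_+\,\alpha.
\end{equation}
In particular the monomial $s=\prod_{\mu(\theta^\vee)=1}a_\mu$ has degree $2h$. We define
\[
L=\sum_{\beta\text{ long}}A_\beta\,(T_{\beta^\vee}-1),\qquad
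A_\beta=\frac{\prod_{\mu(\beta^\vee)=1}(1-a_\mu e^\mu)}{(1-e^\beta)(1-qe^\beta)\prod_{\alpha(\beta^\vee)=1}(1-e^\alpha)}.
\]
This has the shape of Macdonald's quasi-minuscule operator \cite{M3}. Similar coefficients occur in the monopole operators of quantized Coulomb branches \cite{BFN}. The representation giving Koornwinder's weight is of Wilson type with $d_\beta=0$, and $L$ is then the operator of \cite{K}.

Let $V_\ell$ be the span of the irreducible characters $\chi_\lambda$ with $\lambda(\theta^\vee)\leq\ell$. An invariant Laurent polynomial $f$ lies in $V_\ell$ if and only if $f(z^{\theta^\vee}y)=O(z^\ell)$ as $z\rightarrow\infty$, for generic $y\in\mathbb T$.

\begin{prop}\label{prop:L}
Let $N$ be of Wilson type.
\begin{enumerate}[(i)]
\item $L$ preserves each $V_\ell$, and $\CT\big((Lf)g\Delta\big)=\CT\big(f(Lg)\Delta\big)$ for $f,g\in V_\ell$.
\item If $N$ is strict, then $(L-\gamma_\ell)V_\ell\subset V_{\ell-1}$, where $\gamma_\ell=(q^{-\ell}-1)(1-sq^{\ell-1})$.
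\end{enumerate}
\end{prop}
\begin{proof}
Let $f\in V_\ell$. Where $qe^\beta(x)=1$ we have $q^{\beta^\vee}x=s_\beta x$, so $T_{\beta^\vee}f-f$ is divisible by $1-qe^\beta$. Hence $\delta Lf$ is an anti-invariant Laurent polynomial, and $Lf$ is an invariant one. Next,
\[
A_\beta\Delta=\frac{\prod_\alpha(q^{\alpha(\beta^\vee)_+}e^\alpha;q)_\infty}{\prod_\mu(q^{\mu(\beta^\vee)_+}a_\mu e^\mu;q)_\infty},
\]
so that $T_{-\beta^\vee}(A_\beta\Delta)=A_{-\beta}\Delta$. For $|a_j|<1$ no pole is crossed in this shift. Therefore $\CT(A_\beta\Delta\,g\,T_{\beta^\vee}f)=\CT(A_{-\beta}\Delta\,f\,T_{-\beta^\vee}g)$, which gives the symmetry.

For $z\rightarrow\infty$ we have $A_\beta(z^{\theta^\vee}y)=O(z^{\tau(\beta)})$, with
\[
\tau(\beta)=\sum_\mu\mu(\theta^\vee)_+\mu(\beta^\vee)_+-\sum_\alpha\alpha(\theta^\vee)_+\alpha(\beta^\vee)_+.
\]
If $\beta(\theta^\vee)=0$, then $\tau(\beta)=-d_\beta$. If $\beta(\theta^\vee)=-1$, then $\theta+\beta$ is a long root. So the first sum is zero by Definition \ref{def:Wilson}(i), the root $\theta+\beta$ contributes to the second, and $\tau(\beta)\leq-1$. If $\beta(\theta^\vee)=1$, then $\theta-\beta$ is a long root, so $\mu(\theta^\vee)=1$ implies $\mu(\beta^\vee)\geq0$. By \eqref{eq:half} the first sum is $h$. The second exceeds $\sum_\alpha\alpha(\theta^\vee)_+\alpha(\beta^\vee)=h$, because $\alpha=\theta-\beta$ contributes $-1$ to the latter. Again $\tau(\beta)\leq-1$.

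Finally $A_{-\theta}\rightarrow1$, and $A_\theta\rightarrow s/q$ by \eqref{eq:half}. Hence $Lf=O(z^\ell)$. In the strict case only $\beta=\pm\theta$ contribute to the order $z^\ell$, and they multiply the leading term of $f$ by $(s/q)(q^\ell-1)+q^{-\ell}-1=\gamma_\ell$.
\end{proof}

\subsection{The product formula in the strict case}
If $N$ is not self-dual, $\sigma$ may take negative values. The operator $L$ then replaces Lemma \ref{lem:degree}.

\begin{thm}\label{thm:strict}
Let $N$ be strict. Then \eqref{eq:main} holds. Moreover, $(1-s)/H(a)$ is a polynomial, and
\begin{equation}\label{eq:second}
\sum_mc_m\,m_im_j=\begin{cases}\dim N_j,&i=j,\\0,&i\neq j.\end{cases}
\end{equation}
\end{thm}
\begin{proof}
We have $\langle Lf\rangle=0$, since $L$ is symmetric and $L1=0$. The matrix entries of $L$ are polynomials in $a$ of degree at most $2h$. By induction, Proposition \ref{prop:L}(ii) shows that for $f\in V_\ell\cap\mathbb Z[P]$
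\begin{equation}\label{eq:moments}
(s;q)_\ell\,\langle f\rangle\ \text{ is a polynomial in $a$ of degree at most }2h\ell.
\end{equation}
In particular $\langle f\rangle$ stays bounded when $a$ tends to infinity along a line on which $s\neq0$ away from the origin.

\emph{Step 1: finiteness.} Put $U=(s;q)_\infty/Z$ and $b(a)=U(a)/U(qa)$. Then
\begin{equation}\label{eq:b}
\frac{b}{(s;q)_{2h}}=\frac{Z(qa;q)}{Z(a;q)}=\Big\langle\prod_\mu(1-a_\mu e^\mu)\Big\rangle=\prod_{m,k}(q^ka^m;q)_{|m|}^{c_{m,k}}.
\end{equation}
The function inside the brackets lies in $V_{2h}$. By \eqref{eq:moments}, Lemma \ref{lem:Laurent} and the integrality of $Z$, we get $b\in\mathbb Z[q,a]$, with constant term $1$. We have $U=\prod_{k\geq0}b(q^ka)$, and $1/U$ is holomorphic on the polydisc $|q|,|a_j|<1$. So $b$ has no zeros there. By Lemma \ref{lem:Kronecker} and \eqref{eq:b} only finitely many $C_m$ are nonzero. By Theorem \ref{thm:admissible} we can now write
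\begin{equation}\label{eq:Pi}
Z=\Pi\,\prod_m(a^m;q)_\infty^{-C_m(1)},\qquad \Pi=\prod_{m,k}(a^m;q)_k^{c_{m,k}}.
\end{equation}
Here $\Pi$ is a rational function, of degree $\kappa=\sum c_{m,k}\,k|m|$ in $a$. We must show that $\Pi=1$.

\emph{Step 2: $\Pi$ is a polynomial.} Fix $0<q<1$, and restrict to a line $a=tv$ with all $|v_j|=1$. Then $\Pi=U_1/U$, where $U_1=(s;q)_\infty\prod_m(a^m;q)_\infty^{C_m(1)}$. Let $|t_0|\geq1$. The order of $U_1$ at $t_0q^{-k}$ is the same for all $k\geq0$. The order of $U$ at $t_0q^{-k}$ is nondecreasing in $k$, because $b$ is a polynomial. For large $k$ the two orders agree, because $\Pi$ is rational. Hence $\Pi$ is regular at $t_0$. It is also regular for $|t|<1$. So $\Pi(tv)$ is a polynomial of degree $\kappa$ in $t$ for all such $v$, and $\Pi$ is a polynomial of degree $\kappa\geq0$ in $a$.

\emph{Step 3: $\kappa=0$.} Put all $a_j=t$ and let $t\rightarrow\infty$ in \eqref{eq:b}. Since the moments stay bounded and $\sum_\mu\mu=0$, the third member is asymptotic to $(-t)^{\dim N}$. Comparing the powers of $t$ and $q$ with the fourth member gives
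\[
\sum_mC_m(1)|m|^2=\dim N,\qquad \kappa+\sum_mC_m(1)\binom{|m|}2=0.
\]
Thus $\sum_mC_m(1)|m|=\dim N+2\kappa$. At $q=0$ the polynomial $\Pi$ has degree at most $\kappa$, so \eqref{eq:Pi} gives $-\deg H(t,\ldots,t)\geq\dim N+\kappa$. By \eqref{eq:Knop} we get $\kappa=0$ and $\Pi=1$. Setting $q=0$ shows that $C_m(1)=c_m$, and \eqref{eq:main} follows.

The value of $b$ at $q=0$ is $(1-s)/H$. Finally, replacing only $a_j$ by $qa_j$ gives
\[
\Big\langle\prod_{\mu\in N_j}(1-a_je^\mu)\Big\rangle=\prod_m(a^m;q)_{m_j}^{c_m}.
\]
For $a=tv$ and $t\rightarrow\infty$ the left hand side is asymptotic to $(-a_j)^{\dim N_j}$. Comparing the powers of $v_i$ gives \eqref{eq:second}.
\end{proof}

\subsection{Orthogonal polynomials}
\begin{thm}\label{thm:polynomials}
Let $N$ be strict, $0<|q|<1$ and $|a_j|<1$.
\begin{enumerate}[(i)]
\item The bilinear form $\langle fg\rangle$ is nondegenerate on each $V_\ell$. The orthogonal complement of $V_{\ell-1}$ in $V_\ell$ is the eigenspace of $L$ in $\mathbb C[P]^W$ for the eigenvalue $\gamma_\ell$.
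\item The Gram determinant of the basis $\{\chi_\lambda\}$ of $V_\ell$ is, up to sign, a finite product of factors $(1-q^ka^m)^{\pm1}$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) The form is defined, since $Z\neq0$ by Theorem \ref{thm:strict}. For $k<\ell$ we have
\[
\gamma_\ell-\gamma_k=(q^{-\ell}-q^{-k})(1-sq^{\ell+k-1})\neq0.
\]
By Proposition \ref{prop:L}, $V_\ell$ is the direct sum of the eigenspaces for $\gamma_0,\ldots,\gamma_\ell$, and distinct eigenspaces are orthogonal. So if $f\in V_\ell$ is orthogonal to $V_\ell$, it is orthogonal to all of $\mathbb C[P]^W$. The invariant function $f\Delta$ then has vanishing Fourier coefficients, and $f=0$.

(ii) As in Step 1 above, the numbers $(s;q)_{2\ell}\langle\chi_\lambda\chi_{\lambda'}\rangle$ are polynomials in $\mathbb Z[q,a]$. At $q=0$, $a=0$ they form a permutation matrix. By (i) the zeros of their determinant in the polydisc lie in the hyperplane $q=0$. A nonempty zero set would be all of this hyperplane, so there are no zeros. Now apply Lemma \ref{lem:Kronecker}.
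\end{proof}

\section{Bilateral sums and the limit $q\rightarrow1$}\label{sec:limits}
Each identity \eqref{eq:main} has two companions, which we derive next.

\subsection{Bilateral sums}
\begin{prop}\label{prop:sum}
Suppose that \eqref{eq:main} holds, and let $0<|q|<1$. Then, as formal power series in $a$ whose coefficients are meromorphic functions on $\mathbb T$,
\[
\sum_{\nu\in Q^\vee}\frac{\prod_\mu(q^{1+\mu(\nu)}a_\mu e^\mu;q)_\infty}{\prod_\alpha(q^{1+\alpha(\nu)}e^\alpha;q)_\infty}
=(q;q)_\infty^r\prod_m(qa^m;q)_\infty^{c_m}.
\]
\end{prop}
\begin{proof}
For $\lambda\in P$ let $f_\lambda=\delta^{-1}\sum_w\varepsilon(w)e^{w\lambda}$. These functions span $\mathbb Z[P]^W$. Put
\[
S(\lambda)=\sum_\nu T_\nu\Big(\frac{\delta f_\lambda}{\Xi}\Big)=\frac1\Xi\sum_{\nu,w}\varepsilon(w)\,q^{\lambda(\nu)+\|\nu\|^2/2}e^{w(\lambda+\nu^*)}.
\]
Then $S(\rho)=1$, and $S$ satisfies \eqref{eq:F} with $q$ replaced by $q^{-1}$. Let $\langle\cdot\rangle_0$ be the moment functional at $a=0$. The function $\lambda\mapsto\langle f_\lambda\rangle_0$ is the value of $\Lambda(e^\lambda)/\Lambda(e^\rho)$ at $a=0$, so it satisfies \eqref{eq:F}. By Lemma \ref{lem:alcove},
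\[
(q;q)_\infty^{-r}\sum_\nu T_\nu\Big(\frac{f}{\prod_\alpha(qe^\alpha;q)_\infty}\Big)=\langle f\rangle_0\big|_{q\rightarrow q^{-1}},\qquad f\in\mathbb Z[P]^W.
\]
Now $Z=\langle\prod_\mu(a_\mu e^\mu;q)_\infty^{-1}\rangle_0$ in $\mathbb Q(q)[[a]]$, and the substitution $q\rightarrow q^{-1}$ turns the power series $1/(z;q)_\infty$ into $(qz;q)_\infty$. Apply this substitution to \eqref{eq:main}.
\end{proof}
For the Askey--Wilson weight this is Bailey's ${}_6\psi_6$ summation.

\subsection{Integrals of gamma functions}
From here on the parameters $a_j$ in gamma functions are additive. We normalize the measure $dy$ on $\mathfrak t$ so that $Q^\vee$ has covolume one, and we put
\[
\Delta_+(x)=\frac{\prod_\mu\Gamma(a_\mu+\mu(x))}{\prod_\alpha\Gamma(\alpha(x))}.
\]
By Stirling's formula, \eqref{eq:decay} says that $\Delta_+$ decays exponentially on $\mathrm i\mathfrak t$.

\begin{thm}\label{thm:gamma}
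Suppose that \eqref{eq:main}, \eqref{eq:index} and \eqref{eq:decay} hold. Then
\begin{equation}\label{eq:first}
\sum_mc_m=\dim N-\dim G,\qquad\sum_mc_m\,m_j=\dim N_j,
\end{equation}
and for $\Re a_j>0$
\[
\frac1{|W|}\int_{\mathfrak t}\Delta_+(\mathrm iy)\,\frac{dy}{(2\pi)^r}=\prod_m\Gamma(m\cdot a)^{c_m}.
\]
\end{thm}
\begin{proof}
By analytic continuation we may assume that $a_j>0$. Let $q=e^{-\hbar}$ with $0<\hbar\leq1$, and let $\Gamma_q(z)=(1-q)^{1-z}(q;q)_\infty/(q^z;q)_\infty$. The set $D_\hbar$ where all $|\alpha(y)|\leq2\pi/\hbar$ is a fundamental domain for $(2\pi/\hbar)Q^\vee$. Let $I(q)$ be the left hand side of the formula to be proved, with $\Gamma$ replaced by $\Gamma_q$ and $\mathfrak t$ by $D_\hbar$. With the parameters $q^{a_j}$, identity \eqref{eq:main} becomes
\begin{equation}\label{eq:Iq}
I(q)=\big((1-q)(q;q)_\infty\big)^{\kappa_0}(1-q)^{\kappa_1(a)}\Big(\frac{1-q}\hbar\Big)^r\prod_m\Gamma_q(m\cdot a)^{c_m},
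\end{equation}
where $\kappa_0=\dim N-\dim G-\sum_mc_m$ and $\kappa_1(a)=\sum_mc_m\,m\cdot a-\sum_ja_j\dim N_j$.

For real $u$ let $t$ be the fractional part of $\hbar u/2\pi$, and put $\phi(u)=\pi^2t(1-t)/\hbar$. Then $\phi(u)\geq\frac\pi2|u|-\frac\hbar4u^2$, with equality for $|u|\leq2\pi/\hbar$. The triple product identity and Poisson summation give
\[
(q;q)_\infty\,\big|(q^{1/2+\mathrm iu};q)_\infty\big|^2=\sqrt{2\pi/\hbar}\,\sum_{k\in\mathbb Z}e^{-2\pi^2(t-\frac12-k)^2/\hbar}.
\]
They also show that $(q;q)_\infty|(q^{\mathrm iu};q)_\infty(q^{1-\mathrm iu};q)_\infty|$ is at most a constant times the right hand side. Since $(q;q)_\infty$ is of exact order $\hbar^{-1/2}e^{-\pi^2/6\hbar}$, we obtain
\[
|\Gamma_q(\tfrac12+\mathrm iu)|\leq Ce^{-\phi(u)},\qquad|\Gamma_q(\mathrm iu)|^{-1}\leq C(1+|u|)\,e^{\phi(u)},
\]
with $C$ independent of $\hbar$. The ratio $|\Gamma_q(a+\mathrm iu)|/\Gamma_q(a)$ increases with $a>0$, as one sees factor by factor. Taking an integer $n\geq a$ and using the functional equation, we get $|\Gamma_q(a+\mathrm iu)|\leq C_a(1+|u|)^ne^{-\phi(u)}$.

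On $D_\hbar$ the terms in $u^2$ cancel by \eqref{eq:index}. So the integrand of $I(q)$ is bounded, uniformly in $\hbar$, by a polynomial in $|y|$ times
\[
\exp\Big(-\frac\pi2\sum_\mu|\mu(y)|+\frac\pi2\sum_\alpha|\alpha(y)|\Big).
\]
By \eqref{eq:decay} and dominated convergence, $I(q)$ tends to the required integral as $q\rightarrow1$.

The number $\sum_mc_m$ is the order of the pole of $H(t,\ldots,t)$ at $t=1$, which is the Krull dimension of $S(N)^G$. As $G$ is semisimple, this is at least $\dim N-\dim G$. So $\kappa_0\leq0$. Since \eqref{eq:Iq} stays bounded, we get $\kappa_0=0$, and then $\kappa_1(a)\geq0$ for all positive $a$. But $\kappa_1(1,\ldots,1)\leq0$ by \eqref{eq:Knop}, so the linear form $\kappa_1$ vanishes. This proves \eqref{eq:first}, and the limit of \eqref{eq:Iq} is the stated formula.
\end{proof}

\subsection{Wilson polynomials}
Let $N$ be of Wilson type. We define an operator on functions on $\mathfrak t_{\mathbb C}$ by
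\[
(\mathcal Lf)(x)=\sum_{\beta\text{ long}}\mathcal A_\beta(x)\big(f(x+\beta^\vee)-f(x)\big),\qquad
\mathcal A_\beta(x)=\frac{\prod_{\mu(\beta^\vee)=1}(a_\mu+\mu(x))}{\beta(x)(1+\beta(x))\prod_{\alpha(\beta^\vee)=1}\alpha(x)}.
\]
Let $\mathcal P_\ell$ be the space of $W$-invariant polynomials of degree at most $2\ell$ in the direction $\theta^\vee$. It is finite-dimensional, since $W\theta^\vee$ spans $\mathfrak t$. For the representation giving Koornwinder's weight, $\mathcal L$ is the second order operator of \cite[Section 6.3]{G}, and $\Delta_+$ is a constant multiple of the weight used there.

\begin{thm}\label{thm:Wilson}
Let $N$ be of Wilson type, assume \eqref{eq:decay}, and let $\Re a_j>0$. Then $\mathcal L$ preserves each $\mathcal P_\ell$, and is symmetric for the bilinear form $\int_{\mathrm i\mathfrak t}fg\,\Delta_+$. If $N$ is strict, this form is nondegenerate on $\mathcal P_\ell$, and the orthogonal complement of $\mathcal P_{\ell-1}$ in $\mathcal P_\ell$ is the eigenspace of $\mathcal L$ for the eigenvalue
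\[
\ell(\ell+S-1),\qquad S=\sum_{\mu(\theta^\vee)=1}a_\mu.
\]
\end{thm}
\begin{proof}
Where $\beta(x)=-1$ we have $x+\beta^\vee=s_\beta x$. As in Proposition \ref{prop:L}, it follows that $\mathcal L$ maps invariant polynomials to invariant polynomials. The function
\[
\mathcal A_\beta\Delta_+=\frac{\prod_\mu\Gamma(a_\mu+\mu(x)+\mu(\beta^\vee)_+)}{\prod_\alpha\Gamma(\alpha(x)+\alpha(\beta^\vee)_+)}
\]
is holomorphic and decays exponentially on $\mathrm i\mathfrak t-[0,1]\beta^\vee$, and the shift by $-\beta^\vee$ turns it into $\mathcal A_{-\beta}\Delta_+$. This gives the symmetry.

Write $x=y+z\theta^\vee$ with $\theta(y)=0$ and $y$ generic. For $\beta\neq\pm\theta$, counting factors shows that $\mathcal A_\beta$ has degree
\[
\tau(\beta)+\tau(s_\theta\beta)+|\beta(\theta^\vee)|
\]
in $z$, with $\tau$ as in the proof of Proposition \ref{prop:L}. This is at most $-1$ if $\beta(\theta^\vee)=\pm1$, and it equals $-2d_\beta$ if $\beta(\theta^\vee)=0$. By \eqref{eq:half},
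\[
\mathcal A_{\pm\theta}=\tfrac14z^2\pm\tfrac14(S-\tfrac12)z+O(1).
\]
An element of $\mathcal P_\ell$ is even in $z$. The terms $\beta=\pm\theta$ together map it to $O(z^{2\ell})$, and they multiply the coefficient of $z^{2\ell}$ by
\[
\tfrac12\tbinom{2\ell}2+\ell(S-\tfrac12)=\ell(\ell+S-1).
\]
So $\mathcal L$ preserves $\mathcal P_\ell$, and in the strict case it acts by this scalar on $\mathcal P_\ell/\mathcal P_{\ell-1}$. The scalars are distinct, since $\Re S>0$. We conclude as in Theorem \ref{thm:polynomials}(i), using that an exponentially decaying function is determined by its moments.
\end{proof}

\section{The exceptional root systems}\label{sec:exc}
Finally we apply the theory to the exceptional groups, and we compute the exponents for $E_6$ and $E_7$.

\subsection{Four families}
\begin{thm}\label{thm:exceptional}
Let $N$ be one of the following:
\begin{enumerate}[(i)]
\item four copies of the $7$-dimensional representation of $G_2$,
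\item three copies of the $26$-dimensional representation of $F_4$,
\item a sum of four $27$-dimensional irreducible representations of $E_6$, of either kind,
\item three copies of the $56$-dimensional representation of $E_7$.
\end{enumerate}
Then $N$ is strict and satisfies \eqref{eq:decay}. Consequently Theorems \ref{thm:strict}, \ref{thm:polynomials}, \ref{thm:gamma}, \ref{thm:Wilson} and Proposition \ref{prop:sum} apply, with $s=(a_1\cdots a_p)^n$ and $n=2,6,6,12$, respectively.
\end{thm}
\begin{proof}
Let $R_0$ be the system of roots orthogonal to $\theta$. Grading by $\theta^\vee$ gives the following representations of type $R_0$, denoted by their dimensions and up to duality.
\[
\begin{array}{c|c|c|c|c|c|c}
R&h&R_0&\mu(\theta^\vee)=1\text{ in }N_j&\mu(\theta^\vee)=0\text{ in }N_j&\alpha(\theta^\vee)=1&d_\beta\\ \hline
G_2&4&A_1&2&3&4&\\
F_4&9&C_3&6&14&14'&5-3\cdot1\\
E_6&12&A_5&6&15&20&6-4\cdot1\\
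E_7&18&D_6&12&32&32'&8-3\cdot2
\end{array}
\]
Here $14$ and $14'$ are the second and third fundamental representations of $C_3$. In $G_2$ no long root is orthogonal to $\theta$. In each case $|\mu(\theta^\vee)|\leq1$, and $2h$ weights of $N$ have $\mu(\theta^\vee)=1$. So \eqref{eq:index} holds at $\theta^\vee$, and hence everywhere. Since $W$ has no cubic invariant, $N$ is strict.

Let $\xi\neq0$ be dominant, so that $\theta(\xi)>0$. Then
\[
\sum_\alpha\alpha(\xi)_+=2\rho(\xi)=(h-1)\theta(\xi)+2\rho_0(\xi),
\]
where $\rho_0$ belongs to $R_0$. If $\lambda$ is the sum of some of the weights of $N$ with $\mu(\theta^\vee)=0$, then $\sum_\mu\mu(\xi)_+\geq h\theta(\xi)+\lambda(\xi)$ by \eqref{eq:half}. So \eqref{eq:decay} holds if such a $\lambda$ dominates $2\rho_0$. For $G_2$ we can take $\lambda=2\rho_0$. In the other cases we use standard coordinates for $R_0$.

For $F_4$ the positive short roots of $C_3$ give $\lambda=3(4,2,0)$, which dominates $(6,4,2)$. For $E_7$ the half-spin weights with at least two plus signs among the first three give $\lambda=3(4,4,4,0,0,0)$, which dominates $(10,8,6,4,2,0)$. For $E_6$ we may assume that there are two summands of each kind, since dualizing a summand does not affect \eqref{eq:decay}. The weights $\epsilon_i+\epsilon_j$ with $i<j$ and $i+j\leq6$ add up to $(4,3,2,2,1,0)$. With the corresponding weights of the dual they give $\lambda=2(4,2,0,0,-2,-4)$, which dominates $(5,3,1,-1,-3,-5)$.
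\end{proof}

For $G_2$ and $F_4$ the integrals are those of \cite{Gu2} and \cite{I}. For $G_2$, $F_4$ and $E_7$ the weight $\Delta_+$ is nonnegative on $\mathrm i\mathfrak t$ when all $a_j>0$. For $E_6$ it is nonnegative when the summands form two dual pairs with complex conjugate parameters.

\subsection{The exponents for $E_6$ and $E_7$}
The invariants of these groups were studied by computer in \cite{P}. We determine the Hilbert series from \eqref{eq:second}, \eqref{eq:first} and a few known facts. Let $s_\lambda$ be the Schur polynomial in $a_1,\ldots,a_p$.

\begin{thm}\label{thm:E67}
For four copies of the same $27$-dimensional representation of $E_6$,
\[
\sum_mc_ma^m=s_{(3)}+s_{(2,2,2)}+s_{(3,3,3,3)}-s_{(6,6,6,6)}.
\]
For three copies of the $56$-dimensional representation of $E_7$,
\[
\sum_mc_ma^m=s_{(1,1)}+s_{(4)}+s_{(3,3)}+s_{(4,2,2)}+s_{(4,4,4)}+s_{(6,6,6)}-s_{(12,12,12)}.
\]
\end{thm}
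\begin{proof}
Define $g_m$ by $\sum_mg_ma^m=s+\sum_mc_ma^m$. These numbers are invariant under permutations of $m$. For a primitive vector $u$ put $E_u(n)=\sum_{k\geq1}g_{knu}$. This is the multiplicity of the $n$th cyclotomic polynomial in $a^u$ as a factor of $(1-s)/H$, so $E_u(n)\geq0$ by Theorem \ref{thm:strict}. We have
\begin{equation}\label{eq:Jordan}
\sum_dg_{du}=E_u(1),\qquad\sum_dg_{du}\,d^2=\sum_nE_u(n)J(n),
\end{equation}
where $J(n)=1,3,8,12,24,24,48,48,\ldots$ is Jordan's totient of order two. Note that $J(n)\geq72$ for $n\geq9$.

We call $m$ interior if all $m_j>0$, and central if all $m_j$ are equal. The non-interior $g_m$ are the exponents for $p-1$ copies. For these the ring of invariants is a polynomial ring \cite{Sc}. For three copies of the $27$ it has ten cubic generators and one of degree six. For two copies of the $56$ it has one quadratic generator, five quartic ones and one of degree six. By $\mathrm{GL}_{p-1}$-equivariance, the non-interior $g_m$ are therefore the coefficients of $s_{(3)}+s_{(2,2,2)}$, respectively $s_{(1,1)}+s_{(4)}+s_{(3,3)}$.

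Put $v(m)=\sum_{i<j}(m_i-m_j)^2$. Subtracting the non-interior terms in \eqref{eq:first} and \eqref{eq:second} leaves the following sums over the interior vectors.
\[
\begin{array}{c|c|c|c|c}
&\sum g_m&\sum g_m|m|&\sum g_m|m|^2&\sum g_mv(m)\\ \hline
E_6&7&48&360&24\\
E_7&18&132&1152&72
\end{array}
\]
We call $|\mathcal S_pu|\,v(u)$ the cost of the permutation orbit of a primitive $u$. By \eqref{eq:Jordan} this orbit and its multiples contribute the cost times $\sum_nE_u(n)J(n)$ to the last column. They contribute nonnegative amounts to the first and third columns.

\emph{Type $E_6$.} The action of the center shows that $g_m=0$ unless $3$ divides $|m|$. The noncentral orbits of cost at most $24$ are those of $(k\pm1,k,k,k)$, of cost $12$, and of $(k+1,k+1,k,k)$, of cost $24$. For these $E_u(n)=0$ if $n\geq2$. Two contributions of cost $12$ would give $8>7$ in the first column. So there is exactly one orbit $(k+1,k+1,k,k)$. The third column gives $6(4k+2)^2\leq360$, so $k=1$. For $u=(1,1,1,1)$ there remains $\sum_dg_{du}d^2=9$. The largest $d$ with $g_{du}\neq0$ has $J(d)\leq9$, and only multiples of $3$ occur. Hence the only term is $g_{3u}=1$. This proves the first formula.

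\emph{Type $E_7$.} Now $g_m=0$ for odd $|m|$. The tensor square of the $56$ has four distinct irreducible constituents, and in the cube the multiplicities are $4,2,3,1,1,2$, see \cite{Sl}. So the multilinear invariants of degree $2,4,6$ form spaces of dimension $1,4,35$. Products of the symplectic form and the symmetric quartic form give $4$ invariants in degree four and $15+15$ in degree six. They are independent, by the decomposition of tensors for $\mathrm{Sp}_{56}$ into traceless parts. The five remaining dimensions are accounted for by the generator of degree six for two copies, which has symmetry type $(3,3)$. Thus $\sum g_ma^m=s_{(1,1)}+s_{(4)}+s_{(3,3)}$ in degrees below eight.

The noncentral costs are $6$ for $(k\pm1,k,k)$, $24$ for $(k\pm2,k,k)$, $36$ for $(k+1,k,k-1)$, and at least $54$ otherwise. Since $g_{(3,2,1)}=1$, this orbit contributes exactly $36$, and its multiples do not occur. The orbit of $(2,1,1)$ contributes at least $6$. A primitive vector of cost $24$ has odd degree. It can only contribute through some $E_u(n)$ with $n\geq2$, which is too much. So the remaining $36$ comes from orbits of cost $6$. These are determined by their degrees $4,5,7,8,\ldots$, and summing over them gives
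\[
\sum\big(E_u(1)+3E_u(2)\big)=6,\qquad E_u(n)=0\quad(n\geq3).
\]

Put $z_d=g_{(2d,2d,2d)}$ and $M_i=\sum_dz_dd^i$. Then $z_1=1$ and $M_0,M_2\geq0$. The first column gives $3\sum E_u(1)+M_0=12$. Since $E_{(2,1,1)}(1)\geq1$, it follows that $\sum E_u(1)=3$, $\sum E_u(2)=1$ and $M_0=3$. Let $n_0$ be the degree of the orbit with $E_u(2)=1$. Let $n_1\leq n_2\leq n_3$ be the degrees counted with multiplicity $E_u(1)$. The middle columns become
\[
n_0+n_1+n_2+n_3+2M_1=32,\qquad3n_0^2+n_1^2+n_2^2+n_3^2+12M_2=312.
\]
In degrees $4,5,7$ we know that $g_u=E_u(1)-E_u(2)$ equals $1,0,0$. If $n_0\geq8$, then $n_1=4$ and $n_2,n_3\geq8$, which contradicts the second equation. So $n_0\leq7$, $n_1=4$, $n_2=n_0$ and $n_3\geq8$, and
\[
2n_0+n_3=28-2M_1,\qquad4n_0^2+n_3^2=296-12M_2.
\]
In particular $M_2\leq14$. The largest $d$ with $z_d\neq0$ has $J(2d)\leq4M_2$, so $d\leq4$. Then $z_3$ and $z_4$ are values of $E_{(1,1,1)}$, so they are nonnegative, and
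\[
M_1=5+z_3+2z_4,\qquad M_2=9+5z_3+12z_4.
\]
Hence $z_4=0$ and $z_3\leq1$. For $z_3=0$ the equations give $(2n_0-n_3)^2=52$, which is impossible. So $z_2=z_3=1$, $n_0=4$ and $n_3=8$. The noncentral terms of degree at least eight are therefore the orbits of $(4,2,2)$ and $(3,3,2)$, which make up $s_{(4,2,2)}$.
\end{proof}

Together with Theorem \ref{thm:gamma} this proves the integral of type $E_7$ in the introduction. For $E_6$, with $A=a_1+a_2+a_3+a_4$, $m\in\mathbb Z_{\geq0}^4$ and $\mu$ running over the $27$ weights, we obtain
\[
\frac1{|W|}\int_{\mathbb R^6}\frac{\prod_{j=1}^4\prod_\mu\Gamma(a_j+\mathrm i\mu(y))}{\prod_\alpha\Gamma(\mathrm i\alpha(y))}\frac{dy}{(2\pi)^6}
=\frac{\Gamma(3A)}{\Gamma(6A)}\prod_{|m|=3}\Gamma(m\cdot a)\prod_{|m|=2}\Gamma(2A-m\cdot a).
\]

\begin{rem}
Two problems remain open. The hypotheses of Theorems \ref{thm:main} and \ref{thm:strict} leave out a few representations of classical groups in the list of \cite{GN} that are not self-dual, and for these we only have Theorem \ref{thm:admissible}. Furthermore, in the strict case the eigenspaces of $L$ and $\mathcal L$ usually have dimension greater than one, and we have not constructed a distinguished basis in them. In the case treated in \cite{G}, such a basis is provided by the commuting operators of the Hecke algebra.
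\end{rem}

\end{document}
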